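\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{\operatorname{hd}}

\begin{document}

\title{Classical solutions to the $\sigma_k$-Loewner-Nirenberg problem and the topology of the domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $k\geq2$, the solution to the $\sigma_k$-Loewner-Nirenberg problem on a smooth bounded domain $M\subset\R^n$ is locally Lipschitz but need not be differentiable. We determine which topological types of domain carry a classical solution: $M$ is isotopic to a domain with a smooth solution if and only if it can be built from handles of index at most $n-k$. For $k\leq n-3$, this means that the pair $(M,\partial M)$ is $(k-1)$-connected. The existence statement holds in every Riemannian manifold, for every $k$, and for general elliptic functions of the Schouten tensor. In the opposite direction, if a Euclidean domain cannot be built without handles of index at least $j>n-k$, then the solution fails to be $C^1$ on a set of positive $j$-dimensional Hausdorff measure. We also show that on any Riemannian manifold every continuous viscosity solution is smooth near the boundary. This removes a non-degeneracy hypothesis from a recent theorem of Fang and Gursky, whose obstruction our results show to be sharp.
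\end{abstract}

\tableofcontents

\section{Introduction}

By the theorems of Loewner \& Nirenberg \cite{LN74} and Aviles \& McOwen \cite{AM88}, the interior of a compact Riemannian manifold with boundary carries a smooth complete conformal metric of constant negative scalar curvature. If the scalar curvature is replaced by a nonlinear function of the Schouten tensor, the general existence theory only gives Lipschitz metrics, and on some domains nothing better is true. The purpose of this paper is to find out which topological types of domain carry smooth solutions.

Let $n\geq3$, and suppose that
\begin{align}
&\Gamma\subset\R^n\text{ is an open convex symmetric cone with }\Gamma_n^+\subseteq\Gamma\subseteq\Gamma_1^+,\label{s1}\\
&f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)\text{ is symmetric, concave and homogeneous of degree one},\label{s2}\\
&f>0\text{ and }f_{\lambda_i}>0\text{ in }\Gamma,\qquad f=0\text{ on }\partial\Gamma,\qquad f(\tfrac12,\dots,\tfrac12)=1.\label{s3}
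\end{align}
Here $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$, where $\sigma_k$ is the $k$th elementary symmetric polynomial. These assumptions are in force throughout. The main example is $(c_{n,k}\sigma_k^{1/k},\Gamma_k^+)$.

Let $(N^n,g)$ be a smooth Riemannian manifold without boundary. A \emph{domain} is a compact smooth $n$-dimensional submanifold $M\subset N$, each component of which has non-empty boundary. Write $M^\circ$ for its interior and $d$ for the distance to $\partial M$. The fully nonlinear Loewner-Nirenberg problem asks for a metric $g_u=e^{2u}g$ with
\begin{equation}\label{LN}
\begin{cases}
f(\lambda(-g_u^{-1}A_{g_u}))=1,\quad\lambda(-g_u^{-1}A_{g_u})\in\Gamma&\text{in }M^\circ,\\
u(x)\to+\infty&\text{as }d(x)\to0,
\end{cases}
\end{equation}
where $A_g=\frac1{n-2}\big(\operatorname{Ric}_g-\frac{R_g}{2(n-1)}g\big)$ is the Schouten tensor and $\lambda(\cdot)$ is the vector of eigenvalues.

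On Euclidean domains, Gonz\'alez, Li \& Nguyen \cite{GLN18} proved that \eqref{LN} has a unique continuous viscosity solution, which is locally Lipschitz. Duncan \& Nguyen constructed locally Lipschitz solutions on all Riemannian manifolds with boundary, for $\Gamma_k^+$ with $k<\frac n2$ in \cite{DN23} and $k=\frac n2$ in \cite{DN25}. Their solutions are smooth if $(1,0,\dots,0)\in\Gamma$, a condition which excludes $\Gamma_k^+$ for every $k\geq2$. For these cones the solution is not $C^1$ on an annulus (Li \& Nguyen \cite{LN21}), nor on any Euclidean domain with disconnected boundary (Li, Nguyen \& Xiong \cite{LNX23}). The question of which domains admit a $C^2$ solution is raised in \cite{LN21,LNX23}. Recently, Fang \& Gursky \cite{FG26} showed that a smooth solution forces the homology of a Euclidean domain to vanish in degrees above $n-k$. The Euclidean domains with smooth solutions that we know of from the literature are balls, their small perturbations \cite{MP03} and convex domains \cite{Wu26}. All of these are topologically trivial.

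Two integers enter our answer. The first, which appears in \cite[Appendix A]{DN23} following work of Yuan, is
\[
\kappa_\Gamma=\max\{j:(\underbrace{0,\dots,0}_{j},1,\dots,1)\in\Gamma\},\qquad\text{so that}\quad\kappa_{\Gamma_k^+}=n-k.
\]
The second is the \emph{handle dimension} $\hd(M)\leq n-1$. It is the least $j$ such that $M$ has a handle decomposition in which all indices are at most $j$.

\begin{thm}\label{A}
For a domain $M\subset\R^n$, the following are equivalent:
\begin{enumerate}
\item[(a)] $M$ is isotopic to a domain on which \eqref{LN} has a smooth solution;
\item[(b)] $M$ is isotopic to a domain on which the viscosity solution to \eqref{LN} is $C^1$;
\item[(c)] $\hd(M)\leq\kappa_\Gamma$.
\end{enumerate}
\end{thm}

Thus for $\sigma_n$ only balls occur, whereas for $\sigma_2$ in $\R^3$ the isotopy classes that occur are exactly those of handlebodies, of any genus and knotted in any way. For most values of $k$, condition (c) can be read off from homotopy groups.

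\begin{cor}\label{corW}
Let $\Gamma=\Gamma_k^+$ with $2\leq k\leq n-3$. A connected domain $M\subset\R^n$ is isotopic to one on which \eqref{LN} has a smooth solution if and only if $(M,\partial M)$ is $(k-1)$-connected.
\end{cor}

The main part of Theorem \ref{A} is the implication (c)$\Rightarrow$(a). We prove it with no assumption on the ambient manifold. In particular it covers the range $k>\frac n2$, in which \cite{DN23,DN25} do not give even weak solutions on general manifolds.

\begin{thm}\label{B}
Let $M$ be a domain in a Riemannian manifold $(N,g)$.
\begin{enumerate}
\item[(i)] If $\hd(M)\leq\kappa_\Gamma$, then $M$ is isotopic in $N$ to a domain on which \eqref{LN} has a smooth solution. This solution is unique among continuous viscosity solutions.
\item[(ii)] If $\lambda(g^{-1}A_g)\in\overline\Gamma$ on $M$ and \eqref{LN} has a smooth solution on $M$, then $\hd(M)\leq\kappa_\Gamma$.
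\end{enumerate}
\end{thm}

\begin{rmk}
The equivalence of (a) and (c) therefore holds in any manifold with $\lambda(g^{-1}A_g)\in\overline\Gamma$, such as the round sphere. Part (ii) needs some curvature assumption. If $\Sigma^{n-1}$ is closed and hyperbolic, then $\cos^{-2}t\,(dt^2+g_\Sigma)$ is a smooth solution on $[-\frac\pi2,\frac\pi2]\times\Sigma$, and this domain has handle dimension $n-1$.
\end{rmk}

\begin{rmk}
Theorems \ref{A} and \ref{B} classify isotopy classes. They do not decide whether the solution on a given domain with $\hd(M)\leq\kappa_\Gamma$ is smooth, and we make no claim about that question.
\end{rmk}

When (c) fails, the solution is singular on every domain in the isotopy class, and the topology controls the size of the singular set from below. Let $S(u)$ be the set of points of $M^\circ$ with no neighbourhood on which $u$ is $C^1$.

\begin{thm}\label{C}
Let $M\subset\R^n$ be a domain with $j=\hd(M)>\kappa_\Gamma$, and let $u$ be the viscosity solution to \eqref{LN}. Then $S(u)\neq\emptyset$. If $\Gamma=\Gamma_k^+$, then
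\[
\mathcal H^j(S(u))>0.
\]
If in addition $j=n-1$, then $\nabla u$ is locally of bounded variation and its jump set has positive $\mathcal H^{n-1}$-measure.
\end{thm}

The last case includes all domains with disconnected boundary, and all connected domains in $\R^3$ other than handlebodies. It strengthens the non-differentiability theorem of \cite{LNX23}, by a different method. It also shows that jumps of the gradient in codimension one, whose structure is studied in \cite{DN26}, are forced by topology alone. On an annulus $S(u)$ is a round hypersphere \cite{LN21}, so the dimension bound is attained there.

All of these results use the following description of solutions near $\partial M$.

\begin{thm}\label{D}
Let $M$ be a domain in $(N,g)$. Every continuous viscosity solution $u$ to \eqref{LN} is smooth in $M^\circ$ near $\partial M$, and
\begin{equation}\label{asym}
d^{\,l}\,|\nabla^l(u+\ln d)|\to0\quad\text{as }d\to0,\qquad\text{for every }l\geq0.
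\end{equation}
If \eqref{LN} has a smooth solution, then it has no other continuous viscosity solution.
\end{thm}

For Euclidean domains, sharper asymptotics are proved in \cite{LNX23}, and we follow that paper in using Savin's perturbation theorem. The Morse index argument behind Theorem \ref{B}(ii) is due to Fang \& Gursky \cite{FG26}. They assume that $\nabla u\neq0$ near $\partial M$, and remark that boundary regularity would make this assumption unnecessary. Theorem \ref{D} provides it.

We now describe the proof of Theorem \ref{B}(i). No general second derivative estimate is available for \eqref{LN}, so we construct the solution together with the domain, one handle at a time. There are two ingredients.
\begin{enumerate}
\item For each $j\leq\kappa_\Gamma$ we find a path of exact solutions on the products of a $j$-dimensional hyperbolic space with a spherical cap of opening angle $\theta\in[0,\frac\pi2]$. At $\theta=\frac\pi2$ the solution is the hyperbolic metric on a half-space. At $\theta=0$ it is a solution on the solid cylinder $\R^j\times B^{n-j}$. The key point is an ordering of the eigenvalues of the Schouten tensor which keeps the whole path uniformly elliptic. It is here that $j\leq\kappa_\Gamma$ is used.
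\item We bend the boundary near the attaching sphere into a long neck along which $\theta$ varies slowly, and continue the neck as a thin tube around the core of the handle. The models then combine into an approximate solution, which can be corrected because the linearised operator obeys the maximum principle.
\end{enumerate}
The idea of slow bending comes from the surgery theorem of Gromov \& Lawson \cite{GL80} and its versions for curvature conditions on a boundary, due to Lawson \& Michelsohn \cite{LM84} and Sha \cite{Sha87}. Products of hyperbolic spaces and spheres serve as models for surgery necks in the work of Ammann, Dahl \& Humbert \cite{ADH13}. The form of Theorem \ref{A} is analogous to Eliashberg's characterisation of Stein manifolds \cite{El90}.

For Theorem \ref{C} we apply Morse theory to mollifications of $u$, tilted by small linear functions. Critical points of high index can only lie where $\nabla u$ oscillates, and there must be one for almost every tilt. The area formula turns this into a lower bound for a Hessian integral near $S(u)$.

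The paper is organised as follows. Section \ref{sec2} contains the proofs of Theorem \ref{D} and Theorem \ref{B}(ii). In Section \ref{sec3} we prove Theorem \ref{B}(i). In Section \ref{sec4} we prove Theorem \ref{C}, and deduce Theorem \ref{A} and Corollary \ref{corW}. A perturbation lemma is proved in the appendix.\medskip

\noindent\textbf{Notation:} We extend $f$ by zero to $\R^n$. The extension is continuous and non-decreasing in each variable. For a metric $\gamma$, put
\[
F(\gamma)=f(\lambda(-\gamma^{-1}A_\gamma)),
\]
so that the equation in \eqref{LN} reads $F(g_u)=1$, and $F(e^{2c}\gamma)=e^{-2c}F(\gamma)$ for constants $c$. A continuous function $u$ is a viscosity solution if $F(g_\varphi)(x)\geq1$ (resp.\ $\leq1$) whenever a $C^2$ function $\varphi$ touches $u$ from above (resp.\ below) at $x$. We use the transformation laws
\begin{align}
-A_{e^{2u}g}&=\nabla^2u-du\otimes du+\tfrac12|\nabla u|^2g-A_g,\label{lawu}\\
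-(w^{-2}g)^{-1}A_{w^{-2}g}&=g^{-1}\big(-w\nabla^2w+\tfrac12|\nabla w|^2g-w^2A_g\big).\label{laww}
\end{align}
A symmetric tensor is said to lie in $\Gamma$ if its eigenvalues do. Such tensors form an open convex cone which is preserved by adding non-negative tensors. In particular, a tensor in $\Gamma$ has at most $\kappa_\Gamma$ non-positive eigenvalues.

\section{Proof of Theorem \ref{D}: behaviour near the boundary}\label{sec2}

\begin{proof}[Proof of Theorem \ref{D}]
\textbf{Step 1:} We show that $u+\ln d\to0$. Work in a collar on which $d$ is smooth, and write $\nu$ for the differential of $d$. For constants $q>0$ and $a,\delta\in\R$, let
\[
s=d+\delta,\qquad\sigma=s+as^2,\qquad\psi=q\sigma.
\]
Barriers of this form, with $a>0$, appear in \cite[Section 4]{DN23}. Where $\psi>0$, the tensor in brackets in \eqref{laww}, with $w=\psi$, equals
\begin{equation}\label{bar}
P=q^2\Big(\tfrac12\nu\otimes\nu+\tfrac12(1+2as)^2(g-\nu\otimes\nu)-\sigma(1+2as)\nabla^2d-\sigma^2A_g\Big).
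\end{equation}
Recall that $\nabla^2d$ is bounded and annihilates $\nabla d$.

First let $q>1$ and $a,\delta>0$. Since $1+2as\geq1$, we have $P\geq q^2(\frac12-C\sigma)g$ for small $\sigma$, with $C$ independent of $a$ and $\delta$. So there is $\sigma_0=\sigma_0(q)>0$ such that $F(\psi^{-2}g)\geq1$ on $\{\sigma\leq\sigma_0\}$. As $u\to\infty$ at $\partial M$, we can fix $a$ so large that $\{d+ad^2\leq\sigma_0\}$ lies in the collar and $u\geq-\ln(q\sigma_0)$ there. For small $\delta$, the function $u+\ln\psi$ on $\{\sigma\leq\sigma_0\}$ is then non-negative where $\sigma=\sigma_0$, and tends to $+\infty$ at $\partial M$. If it had a negative minimum $-c$, then $\varphi=-\ln\psi-c$ would touch $u$ from below with $F(g_\varphi)\geq e^{2c}>1$, which is impossible. Hence $u\geq-\ln\psi$. Letting $\delta\to0$ gives $\liminf_{d\to0}(u+\ln d)\geq-\ln q$.

Now let $q<1$ and $a,\delta<0$, and consider the region $\{0<s<1/|a|\}$. There $|1+2as|\leq1$ and $0<\sigma\leq1/(4|a|)$. By \eqref{bar}, $P\leq q^2(\frac12+C/|a|)g\leq\frac12g$ if $|a|$ is large, so $F(\psi^{-2}g)\leq1$. The function $u+\ln\psi$ tends to $-\infty$ at both ends of the region, and as before it cannot have a positive maximum. Letting $\delta\to0$ gives $\limsup_{d\to0}(u+\ln d)\leq-\ln q$. Step 1 follows on sending $q\to1$.\medskip

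\noindent\textbf{Step 2:} We prove smoothness and \eqref{asym}. We use the following theorem of Savin \cite[Theorem 1.1]{Sav07}. Let $G(X,p,z,x)$ be non-decreasing in $X$, with $G(0,0,0,x)=0$, and suppose that $G$ is $C^2$ and uniformly elliptic for $|X|,|p|,|z|\leq\delta$. Then any viscosity solution to $G=0$ in a ball with sufficiently small sup norm has $C^{2,\alpha}$ norm at most $\delta$ in the ball of half the radius. The smallness required depends only on the ball, $\delta$, $\alpha$ and the bounds on $G$.

Let $x_i$ be any sequence with $d(x_i)\to0$. Take Fermi coordinates at the point of $\partial M$ nearest to $x_i$, and dilate them by $1/d(x_i)$. On the closed ball $\overline B$ of radius $\frac12$ about $(0,\dots,0,1)$, the metrics $\gamma_i=d^{-2}g$ converge smoothly to the hyperbolic metric. The functions $v_i=u+\ln d$ solve $F(e^{2v_i}\gamma_i)=1$ in the viscosity sense, and tend to zero uniformly by Step 1.

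At the hyperbolic metric $\gamma$, the linearisation of $v\mapsto F(e^{2v}\gamma)$ is $\frac2n\Delta-2$, which is invertible under Dirichlet conditions. So for large $i$ the implicit function theorem gives solutions $\bar v_i$ to $F(e^{2\bar v_i}\gamma_i)=1$ which tend to zero in $C^{2,\alpha}(\overline B)$, and hence in $C^\infty_{\rm loc}(B)$. Savin's theorem applies to $v_i-\bar v_i$, with constants independent of $i$. Together with Schauder estimates, it shows that $v_i$ is smooth near the centre of $B$ and tends to zero there with all derivatives. Since the sequence was arbitrary, the claim follows.\medskip

\noindent\textbf{Step 3:} Let $u$ be a smooth solution and $\widetilde u$ a continuous viscosity solution. By Step 1, $\widetilde u-u\to0$ at $\partial M$. If $c\neq0$ were a positive maximum or a negative minimum of $\widetilde u-u$, then the test function $u+c$, for which $F(g_{u+c})=e^{-2c}$, would give a contradiction. Hence $\widetilde u=u$.
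\end{proof}

By \eqref{asym}, for small $d_1>0$ the domain $M_1=\{d\geq d_1\}$ is diffeomorphic to $M$, the function $u$ is smooth near $\partial M_1$, and its outward normal derivative on $\partial M_1$ is positive. This lets us use the following fact.

\begin{lem}\label{morse}
A Morse function $\varphi$ on $M_1$ with positive outward normal derivative on $\partial M_1$ has a critical point of index at least $\hd(M)$.
\end{lem}

\begin{proof}
Let $C>\max\varphi$. Choose a non-decreasing function $\chi$ of the outward coordinate in a thin collar which vanishes on the inner side, and satisfies $\chi=1$ and $\chi'>0$ on $\partial M_1$. Then $\varphi+\chi(C-\varphi)$ has the same critical points as $\varphi$, and $\partial M_1$ is its top level set. It therefore defines a handle decomposition with one handle for each critical point, of the same index \cite{Mil63}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(ii)]
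At a critical point of $u$, \eqref{lawu} gives $\nabla^2u=-A_{g_u}+A_g\in\Gamma+\overline\Gamma\subset\Gamma$. Let $\varphi$ be a Morse function close to $u$ in $C^2(M_1)$. Its critical points lie near those of $u$, so $\nabla^2\varphi\in\Gamma$ at each of them, and their indices are at most $\kappa_\Gamma$. Now apply Lemma \ref{morse}.
\end{proof}

\section{Proof of Theorem \ref{B}(i): construction of smooth solutions}\label{sec3}

\subsection{Set-up and reduction to a single handle}

Let $M_0\subset N$ be a domain and $1\leq j\leq n-1$. Let $D\subset N$ be an embedded closed $j$-disc which meets $M_0$ only in $\partial D\subset\partial M_0$, and does so transversally. To \emph{attach a $j$-handle} to $M_0$ along $D$ is to add a thin tubular neighbourhood of $D$ and round the corner. The result is well defined up to isotopy. To attach a $0$-handle is to add a disjoint ball.

\begin{prop}\label{handle}
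Suppose that $M_0$ is empty or that \eqref{LN} has a smooth solution on $M_0$. Let $M'$ be obtained from $M_0$ by attaching a handle of index $j\leq\kappa_\Gamma$. Then $M'$ is isotopic to a domain on which \eqref{LN} has a smooth solution.
\end{prop}

We first show that this implies the theorem.

\begin{proof}[Proof of Theorem \ref{B}(i)]
Choose a Morse function on $M$ which has $\partial M$ as its top level set, distinct critical values, and indices at most $\kappa_\Gamma$. Its regular sublevel sets are domains in $N$. Up to isotopy, passing a critical value attaches one handle \cite{Mil63}. We apply Proposition \ref{handle} to each handle in turn, using the isotopy extension theorem to carry the remaining handles along. Uniqueness is part of Theorem \ref{D}.
\end{proof}

To prove Proposition \ref{handle} we will correct an approximate solution. Say that a family of Riemannian $n$-manifolds $(X,\gamma)$ has \emph{uniformly bounded geometry} if there are constants $C_0,C_1,\dots$ with the following property: every point of every member is the centre of a chart, defined on the unit ball of $\R^n$, in which $C_0^{-1}\delta_{ab}\leq\gamma_{ab}\leq C_0\delta_{ab}$ and $|\partial^l\gamma_{ab}|\leq C_l$. Such metrics are complete. The next lemma is a uniform version of the deformation result of Mazzeo \& Pacard \cite{MP03}. It is proved in Appendix \ref{app}.

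\begin{lem}\label{pert}
Let $(X,\gamma)$ belong to a family with uniformly bounded geometry. Suppose that $\lambda(-\gamma^{-1}A_\gamma)$ takes values in a compact set $K\subset\Gamma$.
\begin{enumerate}
\item[(i)] Every bounded smooth function $v$ with $F(e^{2v}\gamma)=1$ satisfies $|v|\leq\frac12\sup|\ln F(\gamma)|$.
\item[(ii)] There is $\ep_0>0$, depending only on the family, $K$ and $f$, such that if $\sup|\ln F(\gamma)|\leq\ep_0$, then there is exactly one such function $v$.
\end{enumerate}
\end{lem}

\subsection{The model solutions}

Fix $j$ with $1\leq j\leq\kappa_\Gamma$, and let $m=n-j$. Write $(t,x)$ for points of $\R\times\R^{j-1}$, write $\eta$ for points of the open unit ball $B^m$, and let $r=|\eta|$. For $\theta\in[0,\frac\pi2]$, define
\begin{equation}\label{gtheta}
h_\theta=dr^2+\frac{\sin^2(\theta r)}{\theta^2}\,g_{\mathbb S^{m-1}},\qquad\bar g_\theta=dt^2+e^{-2\theta t}|dx|^2+h_\theta.
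\end{equation}
At $\theta=0$, formulas of this kind are understood as limits. The metric $\bar g_\theta$ is the product of a space form of curvature $-\theta^2$ and a unit ball in a space form of curvature $\theta^2$. Its Schouten tensor has eigenvalue $-\frac12\theta^2$ on the first factor and $\frac12\theta^2$ on the second.

Let $W=W(r)$ be a smooth positive radial function on $B^m$. By \eqref{laww}, the negative of the Schouten tensor of $W^{-2}\bar g_\theta$ has eigenvalues
\begin{equation}\label{abc}
\begin{aligned}
a&=-WW''+\tfrac12W'^2-\tfrac12\theta^2W^2&&\text{(multiplicity $1$)},\\
b&=-\theta\cot(\theta r)\,WW'+\tfrac12W'^2-\tfrac12\theta^2W^2&&\text{(multiplicity $m-1$)},\\
c&=\tfrac12W'^2+\tfrac12\theta^2W^2&&\text{(multiplicity $j$)}.
\end{aligned}
\end{equation}
We define $b$ by this formula even if $m=1$. For $W=\cos(\theta r)/\theta$ we have $a=b=c=\frac12$.

\begin{prop}\label{model}
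For every $\theta\in[0,\frac\pi2]$ there is a smooth radial function $V_\theta$ on $B^m$ such that $W_\theta=(1-r^2)e^{V_\theta}$ satisfies $F(W_\theta^{-2}\bar g_\theta)=1$. Moreover:
\begin{enumerate}
\item[(i)] the eigenvalues \eqref{abc} lie in a compact set $K_0\subset\Gamma$ independent of $\theta$;
\item[(ii)] $(1-r)^l|\partial_\eta^lV_\theta|\leq C_l$ for all $l\geq0$, and $|V_\theta-V_{\theta'}|\leq C|\theta-\theta'|$, with constants independent of $\theta$ and $\theta'$;
\item[(iii)] $W_{\pi/2}=\frac2\pi\cos\frac{\pi r}2$.
\end{enumerate}
\end{prop}

\begin{proof}
Call $W$ a \emph{profile} for $\theta$ if it is smooth, positive and radial, $F(W^{-2}\bar g_\theta)=1$, and $\ln(W/(1-r^2))$ is bounded. The function in (iii) is a profile for $\theta=\frac\pi2$. In Steps 1--3 we estimate an arbitrary profile for $\theta<\frac\pi2$. The resulting estimates clearly hold for the function in (iii) as well. In Step 4 we use them to continue in $\theta$.\medskip

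\noindent\textbf{Step 1:} We bound the eigenvalues at $r=0$. We claim that $c(0)<\frac12$. This is clear if $\theta=0$. If $\theta>0$, choose $o\in B^m\setminus\{0\}$ so close to $0$ that $\widetilde W=\theta^{-1}\cos(\theta\operatorname{dist}_{h_\theta}(\cdot,o))$ is positive on the closed ball. All eigenvalues for $\widetilde W^{-2}\bar g_\theta$ equal $\frac12$. The function $v=\ln(\widetilde W/W)$ tends to $+\infty$ as $r\to1$, and at its minimum \eqref{lawu} gives $e^{2v}\geq f(\frac12,\dots,\frac12)=1$. Thus $\theta W(0)\leq\theta\widetilde W(0)<1$, which proves the claim.

Since $a(0)=b(0)$ and $c(0)\geq0$, the equation and the monotonicity of $f$ now give
\begin{equation}\label{centre}
c(0)<\tfrac12<a(0)=b(0)\leq b_*,\qquad\text{where}\quad b_*=\frac1{f(\underbrace{0,\dots,0}_j,1,\dots,1)}.
\end{equation}
The number $b_*$ is finite because $j\leq\kappa_\Gamma$.\medskip

\noindent\textbf{Step 2:} We show that
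\begin{equation}\label{order}
0\leq c\leq a\leq b\leq b_*\qquad\text{on }[0,1).
\end{equation}
Set
\[
X=b-a,\qquad Y=a-c,\qquad\beta=-W'/W,\qquad\alpha=\theta\cot(\theta r)+\beta.
\]
Differentiating \eqref{abc} gives $b'=-\alpha X$ and $c'=\beta Y$. Differentiating the equation gives $a'+\mu_1b'+\mu_2c'=0$. Here $\mu_1\geq0$ and $\mu_2>0$ are the sums of the partial derivatives of $f$ in the $b$-entries and in the $c$-entries, divided by its derivative in the $a$-entry. They are continuous on $[0,1)$. Therefore
\begin{equation}\label{coop}
X'=-(1+\mu_1)\alpha X+\mu_2\beta Y,\qquad Y'=\mu_1\alpha X-(1+\mu_2)\beta Y.
\end{equation}

By \eqref{centre} and \eqref{abc}, $X(0)=0$, $Y(0)>0$ and $W''(0)<0$. Let $(0,r_1)$ be the largest interval on which $Y>0$ and $W'<0$. On it $\alpha,\beta>0$. The first equation in \eqref{coop} shows that $X'>0$ wherever $X<0$, so $X\geq0$ on $[0,r_1)$. The second equation then gives $Y'\geq-(1+\mu_2)\beta Y$. If $r_1<1$, it follows that $Y(r_1)>0$. Hence at $r_1$
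\[
0<X+Y=b-c=-\theta\cot(\theta r)\,WW'-\theta^2W^2,
\]
so that $W'(r_1)<0$. This contradicts the choice of $r_1$. Thus $r_1=1$, and $b'=-\alpha X\leq0$ throughout, which proves \eqref{order}.

In particular the eigenvalues lie in $K_0=\{\lambda\in[0,b_*]^n:f(\lambda)=1\}$, a compact subset of $\Gamma$. As $c$ is the smallest of them, we also have $c\leq\frac12$. Consequently
\begin{equation}\label{lip}
|W'|\leq1,\qquad W\leq1-r.
\end{equation}

\noindent\textbf{Step 3:} We bound higher derivatives. Fix a point $p$, and rescale both $W$ and distances by $1/W(p)$. By \eqref{lip}, the ball of radius $\frac12$ about $p$ in the rescaled metric lies in $\R^j\times B^m$, and the rescaled function takes values in $[\frac12,\frac32]$ there. By \eqref{laww}, \eqref{order} and \eqref{lip} it is bounded in $C^2$. The equation is concave, and uniformly elliptic on the convex hull of $K_0$. The Evans-Krylov and Schauder estimates \cite{GT} therefore give
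\begin{equation}\label{high}
W^l|\partial_\eta^l\ln W|\leq C_l\qquad(l\geq1),
\end{equation}
with constants independent of $\theta$ and of the profile.\medskip

\noindent\textbf{Step 4:} We continue in $\theta$. By \eqref{lip} and \eqref{high}, the metrics $W^{-2}\bar g_{\theta'}$ have uniformly bounded geometry, where $W$ ranges over these profiles and $\theta'$ over $[0,\frac\pi2]$. In particular, by Lemma \ref{pert}(i), each $\theta$ has at most one profile. If $W$ is a profile for $\theta$, then by \eqref{abc} and \eqref{lip}, replacing $\bar g_\theta$ by $\bar g_{\theta'}$ changes the eigenvalues by at most $C|\theta-\theta'|$.

Lemma \ref{pert} thus gives $\ep_1>0$, independent of $\theta$, with the following property. If $|\theta-\theta'|\leq\ep_1$, there is a unique bounded $v$ with $F(e^{2v}W^{-2}\bar g_{\theta'})=1$, and $|v|\leq C|\theta-\theta'|$. By uniqueness, $v$ is invariant under $O(m)$ and under the isometries of the first factor. So $e^{-v}W$ is a profile for $\theta'$.

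Starting from $\frac\pi2$, we reach every $\theta\in[0,\frac\pi2]$ in a bounded number of steps. This proves existence, the Lipschitz estimate in (ii), and a uniform bound for $V_\theta$. The other bounds in (ii) now follow from \eqref{high}.
\end{proof}

\subsection{The neck}

We next construct a domain in $\R\times\R^m$, with coordinates $(z,y)$, which joins a half-space to a solid cylinder and is foliated by spherical caps. Fix a smooth non-decreasing function $\Theta$ with $\Theta=0$ on $(-\infty,-1]$, $\Theta>0$ on $(-1,\infty)$ and $\Theta=\frac\pi2$ on $[0,\infty)$. For small $\delta>0$, let
\[
\theta(t)=\Theta(\delta t),\qquad R(t)=\frac\pi2\exp\int_0^t\theta(s)\,ds,\qquad Z(t)=1+\int_0^tR(s)\,ds.
\]
Define the smooth map $E:\R\times\overline{B^m}\to\R\times\R^m$ by
\[
E(t,\eta)=\Big(Z-R\,\frac{1-\cos(\theta r)}\theta,\ \ R\,\frac{\sin(\theta r)}{\theta r}\,\eta\Big).
\]
For $t\leq-1/\delta$ the function $R$ is a constant $R_-$, and $E(t,\eta)=(Z(t),R_-\eta)$. For $t\geq0$ we have $R=\frac\pi2Z$, and
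\begin{equation}\label{polar}
E(t,\eta)=e^{\pi t/2}\Big(\cos\frac{\pi r}2,\ \frac\eta r\sin\frac{\pi r}2\Big).
\end{equation}

\begin{lem}\label{neck}
For small $\delta$, the map $E$ is a diffeomorphism from $\R\times B^m$ onto an open set $U_\delta$ with smooth boundary. This boundary is obtained by rotating about the $z$-axis a curve which consists of the half-line $\{|y|=R_-,\ z\leq Z(-1/\delta)\}$ followed by a graph $z=\zeta(|y|)$ over $|y|\geq R_-$, where $\zeta=0$ for $|y|\geq1$. Moreover, for every $l$,
\begin{equation}\label{pull}
R^{-2}E^*(dz^2+|dy|^2)=dt^2+h_{\theta(t)}+O(\delta)\qquad\text{in }C^l(\R\times\overline{B^m}).
\end{equation}
\end{lem}

\begin{proof}
For fixed $t$, the map $E(t,\cdot)$ parametrises a spherical cap, or a flat disc if $\theta=0$. Its induced metric is $R^2h_\theta$ and its unit normal is $\mathbf n=(\cos\theta r,\frac\eta r\sin\theta r)$. Since $R'=\theta R$ and $Z'=R$,
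\[
\partial_tE=R\big(\mathbf n+\theta'G(\theta,\eta)\big),
\]
where $G$ is smooth on $[0,\frac\pi2]\times\overline{B^m}$ and independent of $\delta$. This gives \eqref{pull}, and shows that $E$ is an immersion with $\langle\partial_tE,\mathbf n\rangle>0$.

The open cap at time $t$ is a graph over $\{|y|<\varrho(t)\}$, where $\varrho=R\sin\theta/\theta$. Since $|\cot\theta-1/\theta|\leq\theta$,
\[
\varrho'/\varrho=\theta+\theta'(\cot\theta-1/\theta)\geq(1-C\delta)\theta.
\]
So $\varrho=R_-$ for $t\leq-1/\delta$, and afterwards $\varrho$ increases strictly to infinity, with $\varrho(0)=1$. For fixed $y$, the times at which the cap lies over $y$ therefore form an interval unbounded above. On this interval the height of the cap has derivative $\langle\partial_tE,\mathbf n\rangle/\cos\theta r>0$. Hence $E$ is injective on $\R\times B^m$. Its image contains the whole vertical line over $y$ if $|y|<R_-$. Otherwise it contains the part of that line above the rim of the last cap with $\varrho=|y|$. The rims trace out a regular embedded curve of the stated form.
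\end{proof}

Thus $\overline{U_\delta}$ is a rounding of the union of $\{z\geq0\}$ and $\{|y|\leq R_-\}$. To define a conformal factor on it, fix a smooth $\chi\geq0$ with support in $(-1,1)$ and integral one, and put
\begin{equation}\label{wdelta}
V(t,\eta)=\int\chi(t-s)\,V_{\theta(s)}(\eta)\,ds,\qquad w_\delta(E(t,\eta))=R(t)(1-r^2)e^{V(t,\eta)}.
\end{equation}
By Proposition \ref{model}(iii) and \eqref{polar},
\begin{equation}\label{ends}
w_\delta=z\quad\text{for }t\geq1,\qquad w_\delta=R_-W_0(y/R_-)\quad\text{for }t\leq-1/\delta-1.
\end{equation}
By Proposition \ref{model}(ii), uniformly in $t_0$ and $\delta$,
\begin{equation}\label{Vest}
(1-r)^l|\partial_t^i\partial_\eta^lV|\leq C_{i,l},\qquad|V(t,\cdot)-V_{\theta(t_0)}|\leq C\delta\quad\text{for }|t-t_0|\leq1.
\end{equation}

\subsection{Proof of Proposition \ref{handle}}

\begin{proof}
Suppose first that $j=0$. On a geodesic ball of radius $\ep$, the metric $\ep^{-2}g$ converges smoothly to the Euclidean metric on the unit ball as $\ep\to0$. Multiplying it by $4(1-|x|^2)^{-2}$ gives metrics with uniformly bounded geometry whose eigenvalues tend uniformly to $\frac12$. Lemma \ref{pert} then gives a smooth solution on a small ball.

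Now let $j\geq1$. Write $u_0$ for the solution on $M_0$, $D$ for the core of the handle, and $\Lambda=\partial D$.\medskip

\noindent\textbf{Step 1:} We choose coordinates near $D$. Let $z$ be the signed distance to $\partial M_0$, positive in $M_0$. After an isotopy of $D$, we may assume that near $\Lambda$ it is a union of geodesics normal to $\partial M_0$. Prolonging these slightly into $M_0$ gives an open disc $\widetilde D\supset D$, in which a neighbourhood of $\Lambda$ is identified with $\Lambda\times(-z_0,z_0)$.

Choose a $g$-orthonormal frame $e_1,\dots,e_m$ for the normal bundle of $\widetilde D$. Let $g'$ be an auxiliary metric which equals $dz^2+g|_{\partial M_0}$ in Fermi coordinates near $\partial M_0$. After shrinking $\widetilde D$, the map
\[
(\xi,y)\mapsto\exp^{g'}_\xi\Big(\sum_ay_ae_a\Big)
\]
identifies $\widetilde D\times\{|y|<y_0\}$ with a tubular neighbourhood of $\widetilde D$, for small $y_0$. Near $\Lambda$ the vectors $e_a$ are tangent to the level sets of $z$, and these are totally geodesic for $g'$. So $z$ is independent of $y$ there. We obtain coordinates in $\Lambda\times\R\times\R^m$ in which $M_0=\{z\geq0\}$. By construction,
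\begin{equation}\label{coords}
g=g_{\widetilde D}+|dy|^2\quad\text{along }\widetilde D,\qquad g=g_\Lambda+dz^2+|dy|^2\quad\text{along }\Lambda.
\end{equation}

\noindent\textbf{Step 2:} We define the new domain and an approximate solution. Fix a small $\delta$, and let $\ep>0$ be much smaller. Define $M_{\delta,\ep}$ to be $\Lambda\times\ep\overline{U_\delta}$ in the coordinates near $\Lambda$, the tube $\{|y|\leq\ep R_-\}$ over the rest of $D$, and $M_0$ elsewhere. By Lemma \ref{neck} these pieces fit together, and $M_{\delta,\ep}$ is obtained from $M_0$ by attaching a handle along $D$. It is therefore isotopic to $M'$.

On the neck we use the coordinates $(t,\eta)$ given by $(z,y)=\ep E(t,\eta)$. Let $\chi_1(t)$ be a cutoff function which equals $0$ for $t\leq2$ and $1$ for $t\geq3$. Define $\widehat w$ on the interior of $M_{\delta,\ep}$ by
\[
\widehat w=\begin{cases}
\ep R_-W_0(y/(\ep R_-))&\text{on the tube},\\
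\ep\,w_\delta(z/\ep,y/\ep)&\text{on the neck, for }t\leq2,\\
z\,(e^{-u_0}/z)^{\chi_1(t)}&\text{on the neck, for }1\leq t\leq4,\\
e^{-u_0}&\text{on the rest of }M_0.
\end{cases}
\]
By \eqref{ends} the definitions agree where they overlap. The function $\widehat w$ is smooth and positive, and tends to zero at the boundary. Put $\widehat g=\widehat w^{-2}g$.\medskip

\noindent\textbf{Step 3:} We compare $\widehat g$ with exact solutions in three regions.\smallskip

\emph{The original domain.} By Theorem \ref{D}, the metric $g_{u_0}$ has bounded geometry, and its eigenvalues tend to $\frac12$ at $\partial M_0$. So they lie in a compact set $K_1\subset\{f=1\}$ containing $(\frac12,\dots,\frac12)$. For $1\leq t\leq4$ we have $z\leq e^{2\pi}\ep$ and
\[
\widehat g=e^{-2(1-\chi_1)(u_0+\ln z)}\,g_{u_0}.
\]
There $t=\frac1\pi\ln\big((z^2+|y|^2)/\ep^2\big)$, so the quantities $z^l|\nabla^l\chi_1|$ are bounded independently of $\ep$. By \eqref{asym}, the exponent tends to zero as $\ep\to0$, together with all its $g_{u_0}$-covariant derivatives.\smallskip

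\emph{The neck.} Fix $t_0\in[-1/\delta-3,1]$ and $\xi_0\in\Lambda$. Let $x$ denote normal coordinates on $\Lambda$ at $\xi_0$, divided by $\ep R(t_0)$. Consider the closed box on which $|x|\leq1$, $|t-t_0|\leq1$ and $|\eta|\leq1$. For fixed $\delta$, by \eqref{coords}, the metric $(\ep R(t))^{-2}g$ converges smoothly on this box as $\ep\to0$, uniformly in $t_0$ and $\xi_0$. The limit is
\[
\frac{R(t_0)^2}{R(t)^2}|dx|^2+R(t)^{-2}E^*(dz^2+|dy|^2)
=e^{-2\theta(t_0)(t-t_0)}|dx|^2+dt^2+h_{\theta(t_0)}+O(\delta),
\]
where we have used \eqref{pull}, and the error is $O(\delta)$ in every $C^l$ norm. Up to a translation in $t$, the main term is $\bar g_{\theta(t_0)}$. By \eqref{wdelta},
\[
\widehat g=e^{-2(V-V_{\theta(t_0)})}\,W_{\theta(t_0)}^{-2}\,(\ep R(t))^{-2}g.
\]
Let $\gamma=W_{\theta(t_0)}^{-2}\bar g_{\theta(t_0)}$ be the model metric. By \eqref{Vest}, the function $V-V_{\theta(t_0)}$ is $O(\delta)$, and all its $\gamma$-covariant derivatives are uniformly bounded. By interpolation, each of these derivatives tends to zero with $\delta$. It follows that $\widehat g-\gamma$ and all its derivatives, measured with $\gamma$, tend uniformly to zero if first $\ep\to0$ and then $\delta\to0$.\smallskip

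\emph{The tube.} Near any point of the tube, use normal coordinates on $\widetilde D$ and the coordinates $y$, both divided by $\ep R_-$. By \eqref{coords}, $(\ep R_-)^{-2}g$ converges smoothly to the Euclidean metric $\bar g_0$ as $\ep\to0$. So $\widehat g$ converges to $W_0^{-2}\bar g_0$ in the same sense as above.\medskip

\noindent\textbf{Step 4:} Take $\delta_i\to0$, and choose $\ep_i$ so small that the errors in Step 3 which vanish as $\ep\to0$ are at most $\delta_i$ in $C^i$. The comparison metrics in Step 3 have uniformly bounded geometry, and the three regions overlap in sets of definite width. So the resulting metrics $\widehat g_i$ have uniformly bounded geometry. The distance from $\lambda(-\widehat g_i^{-1}A_{\widehat g_i})$ to the compact set $K_0\cup K_1\subset\{f=1\}$ tends uniformly to zero. For large $i$, Lemma \ref{pert} gives a bounded smooth function $v$ with $F(e^{2v}\widehat g_i)=1$. Then $u=v-\ln\widehat w$ is a smooth solution to \eqref{LN} on $M_{\delta_i,\ep_i}$.
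\end{proof}

\begin{rmk}
The argument for the tube also gives explicit examples. If $\Sigma\subset N$ is a closed submanifold of dimension at most $\kappa_\Gamma$, then \eqref{LN} has a smooth solution on its $\ep$-neighbourhood for all small $\ep$. If instead $N=\R^n$ and $\dim\Sigma>\kappa_\Gamma$, then a tubular neighbourhood has non-zero mod $2$ homology in degree $\dim\Sigma$. By Theorem \ref{C}, the solution on it is not $C^1$.
\end{rmk}

\section{Proof of Theorem \ref{C}: the size of the singular set}\label{sec4}

In this section $M\subset\R^n$, and $u$ is the locally Lipschitz viscosity solution of \cite{GLN18}. Fix $M_1$ as in Lemma \ref{morse}, so close to $M$ that $u$ is smooth in $M^\circ$ outside a compact subset of the interior of $M_1$. Then $S(u)$ is a compact subset of $M_1$. Constants may depend on $u$ and $M_1$.

Let $\rho_\ep\geq0$ be a standard mollifier supported in $B_\ep$, and set
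\[
u_\ep=\rho_\ep*u,\qquad\omega_\ep(x)=\int|\nabla u(y)-\nabla u_\ep(x)|^2\rho_\ep(x-y)\,dy.
\]
Because of the gradient terms in \eqref{lawu}, mollification does not preserve admissibility. The next lemma says that the loss is measured by $\omega_\ep$.

\begin{lem}\label{moll}
For small $\ep$, on a fixed neighbourhood of $M_1$,
\begin{equation}\label{mollineq}
\nabla^2u_\ep+\tfrac12\big(|\nabla u_\ep|^2+\omega_\ep\big)I\in\overline\Gamma.
\end{equation}
\end{lem}

\begin{proof}
Let $u^\tau(x)=\sup_y\{u(y)-|x-y|^2/(2\tau)\}$, where $y$ ranges over a larger compact subset of $M^\circ$. For small $\tau$ these functions are semiconvex and uniformly Lipschitz near $M_1$, and they converge uniformly to $u$. At a point where $u^\tau$ is twice differentiable, its first and second derivatives form a superjet of $u$ at a nearby point. Since $du\otimes du\geq0$, \eqref{lawu} gives
\[
\nabla^2u^\tau+\tfrac12|\nabla u^\tau|^2I\in\overline\Gamma\quad\text{a.e.}
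\]
The singular part of the distributional Hessian of $u^\tau$ is non-negative, and $\overline\Gamma$ is convex. Hence $\nabla^2(\rho_\ep*u^\tau)+\frac12(\rho_\ep*|\nabla u^\tau|^2)I\in\overline\Gamma$.

Now $\Delta u^\tau\geq-C$, so the bounded functions $\nabla u^\tau$ converge to $\nabla u$ in $L^1_{\rm loc}$, and hence in $L^2_{\rm loc}$. Let $\tau\to0$, and note that $\rho_\ep*|\nabla u|^2=|\nabla u_\ep|^2+\omega_\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
\textbf{Step 1:} We locate the critical points of high index. For a small $s>0$, to be fixed, let $\varphi_\ep=u_\ep+\frac s2|x|^2$ and
\[
E_\ep=\{x\in M_1:\ |\nabla\varphi_\ep(x)|<s\text{ and }\nabla^2\varphi_\ep(x)\text{ has at least $j$ negative eigenvalues}\}.
\]
If $s$ and $\ep$ are small and $|p|<s$, then $\varphi_\ep-p\cdot x$ has positive outward normal derivative on $\partial M_1$. By Sard's theorem it is a Morse function for almost every such $p$. By Lemma \ref{morse} it then has a critical point in $E_\ep$. So $\nabla\varphi_\ep(E_\ep)$ contains almost all of $B_s$, and the area formula gives
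\begin{equation}\label{area}
|B_s|\leq\int_{E_\ep}|\det\nabla^2\varphi_\ep|.
\end{equation}

On $E_\ep$ we have $|\nabla u_\ep|\leq C_1s$, where $C_1=1+\max_M|x|$. Fix $s$ so that also $C_1^2s<1$. If $\omega_\ep\leq s$ at some point of $E_\ep$, then $\frac12(|\nabla u_\ep|^2+\omega_\ep)<s$ there, and \eqref{mollineq} gives $\nabla^2\varphi_\ep=\nabla^2u_\ep+sI\in\Gamma$. This is impossible because $j>\kappa_\Gamma$. Hence
\begin{equation}\label{osc}
\omega_\ep>s\quad\text{on }E_\ep.
\end{equation}
Near a point outside $S(u)$, we have $\omega_\ep\to0$ uniformly. So any open set containing $S(u)$ contains $E_\ep$ for all small $\ep$. Since $E_\ep\neq\emptyset$ by \eqref{area}, we conclude that $S(u)\neq\emptyset$.\medskip

\noindent\textbf{Step 2:} From now on $\Gamma=\Gamma_k^+$, so that $n-k+1\leq j\leq n-1$. We bound the integrand in \eqref{area}. By \eqref{mollineq} there is $C_2$, independent of $\ep$, such that $\nabla^2\varphi_\ep+C_2I\in\Gamma_k^+$ near $M_1$. The sum of any $n-k+1$ entries of a vector in $\Gamma_k^+$ is positive. On $E_\ep$ the $n-k+1$ smallest eigenvalues of $\nabla^2\varphi_\ep$ are negative, so it follows that all its eigenvalues are at least $-(n-k+1)C_2$. In particular the $j$ smallest are bounded.

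Let $\psi_\ep=\varphi_\ep+\frac12C_3|x|^2$, with $C_3=2nC_2$. Then $\nabla^2\psi_\ep\in\Gamma_k^+$ near $M_1$. On $E_\ep$, each eigenvalue of $\nabla^2\psi_\ep$ is at least the absolute value of the corresponding eigenvalue of $\nabla^2\varphi_\ep$. Therefore
\begin{equation}\label{det}
|\det\nabla^2\varphi_\ep|\leq C\sigma_{n-j}(\nabla^2\psi_\ep)\quad\text{on }E_\ep.
\end{equation}

\noindent\textbf{Step 3:} We prove that $\mathcal H^j(S(u))>0$, using a standard estimate from the theory of Hessian measures \cite{TW99}. For $1\leq l\leq k$, the Newton tensor $T_{l-1}$ of $\nabla^2\psi_\ep$ is positive and divergence-free, and has trace $(n-l+1)\sigma_{l-1}$. Let $B_r$ be a small ball centred in $M_1$. Let $\chi\geq0$ be a cutoff function supported in $B_{2r}$, with $\chi=1$ on $B_r$ and $|\nabla\chi|\leq2/r$. Since $\nabla\psi_\ep$ is bounded,
\[
l\int\chi^l\sigma_l(\nabla^2\psi_\ep)=-\int T_{l-1}(\nabla\psi_\ep,\nabla\chi^l)\leq\frac Cr\int\chi^{l-1}\sigma_{l-1}(\nabla^2\psi_\ep),
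\]
where all integrals are over $B_{2r}$. Since $n-j<k$, iterating gives
\begin{equation}\label{hess}
\int_{B_r}\sigma_{n-j}(\nabla^2\psi_\ep)\leq Cr^j,
\end{equation}
and the integrand is positive. Cover $S(u)$ by finitely many small open balls of radii $r_i$, centred on $S(u)$. They cover $E_\ep$ when $\ep$ is small. By \eqref{area}, \eqref{det} and \eqref{hess}, we get $|B_s|\leq C\sum_ir_i^j$, with $C$ independent of the cover. As $S(u)$ is compact, this shows that $\mathcal H^j(S(u))>0$.\medskip

\noindent\textbf{Step 4:} Finally, let $j=n-1$. Then $k\geq2$, and every $X\in\overline{\Gamma_k^+}$ satisfies $|X|\leq\operatorname{tr}X$. So \eqref{mollineq} gives $|\nabla^2u_\ep|\leq\Delta u_\ep+C$. Hence $\nabla u$ has bounded variation near $M_1$, and therefore locally in $M^\circ$. Let $\mu=|\nabla^2u|+dx$, a finite measure on a neighbourhood of $M_1$.

Since $\nabla u$ is bounded, the Poincar\'e inequality gives $\omega_\ep(x)\leq C\ep^{1-n}\mu(B_\ep(x))$. By \eqref{osc}, there is $c>0$ such that the $\ep$-neighbourhood of $E_\ep$ is contained in
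\[
G_\ep=\{y:\mu(B_{2\ep}(y))\geq c\,\ep^{n-1}\}.
\]
By \eqref{area} and \eqref{det},
\[
|B_s|\leq C\int_{E_\ep}\rho_\ep*\mu\leq C\mu(G_\ep).
\]
Letting $\ep\to0$ along a sequence, Fatou's lemma shows that $\mu$ gives positive mass to the set where its upper $(n-1)$-dimensional density is positive. This set is $\sigma$-finite for $\mathcal H^{n-1}$. Lebesgue measure vanishes on such sets, and so do the absolutely continuous and Cantor parts of the derivative of a BV function \cite[Proposition 3.92]{AFP}. The jump part of $\nabla^2u$ is therefore non-zero, which means that the jump set of $\nabla u$ has positive $\mathcal H^{n-1}$-measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The implication (a)$\Rightarrow$(b) is clear. Isotopic domains have the same handle dimension, so (b)$\Rightarrow$(c) follows from the first assertion of Theorem \ref{C}. The implication (c)$\Rightarrow$(a) is Theorem \ref{B}(i).
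\end{proof}

\begin{proof}[Proof of Corollary \ref{corW}]
Reversing a handle decomposition shows that $\hd(M)\leq n-k$ if and only if $M$ is obtained from a collar of $\partial M$ by attaching handles of index at least $k$. This implies that $(M,\partial M)$ is $(k-1)$-connected. Conversely, a theorem of Wall \cite[Theorem 3]{Wall71} states that if $(M,\partial M)$ is $l$-connected and $l\leq n-4$, then $M$ has a handle decomposition relative to $\partial M$ with no handles of index at most $l$. Apply this with $l=k-1$, and use Theorem \ref{A}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{pert}: correcting an approximate solution}\label{app}

\begin{proof}
By \eqref{lawu}, the equation $F(e^{2v}\gamma)=1$ reads
\begin{equation}\label{veq}
f\Big(\lambda\big(\gamma^{-1}(\nabla^2v-dv\otimes dv+\tfrac12|\nabla v|^2\gamma-A_\gamma)\big)\Big)=e^{2v}.
\end{equation}

(i) The metric $\gamma$ is complete and has bounded curvature. By Omori's maximum principle \cite{Om67}, there is a sequence of points along which $v\to\sup v$, $|\nabla v|\to0$ and $\nabla^2v\leq o(1)\gamma$. Since $f$ is monotone and continuous, \eqref{veq} gives $e^{2\sup v}\leq\sup F(\gamma)$. In the same way $e^{2\inf v}\geq\inf F(\gamma)$.

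(ii) Define H\"older norms using the given charts, and let $\mathcal N(v)$ be the logarithm of the left hand side of \eqref{veq}, minus $2v$. The map $\mathcal N:C^{2,1/2}\to C^{0,1/2}$ is defined on a ball of uniform size about $0$, where its first two derivatives are uniformly bounded. Its derivative at $0$ has the form
\[
L=a^{ij}\nabla_i\nabla_j-2,
\]
where $a^{ij}$ is uniformly positive definite and uniformly bounded in $C^1$.

By the maximum principle, $\sup|\phi|\leq\frac12\sup|L\phi|$ for bounded $\phi$. Solving Dirichlet problems on an exhaustion of $X$ and applying interior Schauder estimates, we see that $L:C^{2,1/2}\to C^{0,1/2}$ has a uniformly bounded inverse. The function $\mathcal N(0)=\ln F(\gamma)$ is uniformly bounded in $C^1$, so $\|\mathcal N(0)\|_{C^{0,1/2}}\leq C\ep_0^{1/2}$ by interpolation. If $\ep_0$ is small, the contraction mapping principle gives a solution to $\mathcal N(v)=0$ with $\|v\|_{C^{2,1/2}}\leq C\ep_0^{1/2}$.

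By Schauder theory, $v$ is smooth and all its derivatives are bounded. Thus $e^{2v}\gamma$ has bounded geometry, and its eigenvalues lie in a compact subset of $\Gamma$. Applying (i) to this metric shows that there is no other bounded smooth solution.
\end{proof}

\end{document}
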